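\documentclass[10pt]{article}

\usepackage[a4paper,margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[skip=0.45\baselineskip plus 2pt,indent=0pt]{parskip}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\DeclareMathOperator{\ex}{ex}
\newcommand{\E}{\mathbb E}
\newcommand{\Prb}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}

\title{\Large\bfseries Beyond de Caen's bound for Tur\'an densities\\ of hypergraphs with a given number of edges}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Chen, Hou, and Liu showed that an $r$-uniform hypergraph with $m$ edges has Tur\'an density at most $1-c_rm^{-(r-1)/r}$, where $c_r\sim1/(4r^2)$. We prove that, for $m$ large in terms of $r$, the constant $c_r$ can be taken to tend to infinity with $r$. Even for complete hypergraphs, this gains an unbounded factor over de Caen's bound from 1983. We also obtain $c_r=1/5$ for every $r\ge3$ and large $m$, and $c_r=1/(40r)$ for all $m$. The main step shows that the edges spoiled by a random map can be covered by very few vertices.
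\end{abstract}

\section{Introduction}

An \emph{$r$-graph} is a family of $r$-element subsets, called edges, of a finite vertex set. We write $|F|$ for the number of edges of $F$, and $d(S)$ for the number of edges containing a set or vertex $S$. Let $\ex(n,F)$ be the largest size of an $F$-free $r$-graph on $n$ vertices. The \emph{Tur\'an density} of $F$ is $\pi(F)\coloneqq\lim_{n\to\infty}\ex(n,F)/\binom nr$; see~\cite{Keevash11} for a survey. Let $\Pi_r(m)$ be the maximum of $\pi(F)$ over $r$-graphs with $m$ edges.

Sidorenko~\cite{Sidorenko89} proved that $1-\Pi_r(m)\ge1/(m-1)$ for $m\ge2$, and Keevash~\cite{Keevash05} improved this in a lower-order term. Recently Chen, Hou, and Liu~\cite{CHL} found the correct exponent. For $r\ge3$ and $m\ge1$ they showed that
\begin{equation}\label{eq:CHL}
1-\Pi_r(m)\ge\frac1{4r^2}\left(\frac4r\right)^{1/r}\left(1-\frac1r\right)^{2-2/r}m^{-(r-1)/r}.
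\end{equation}
For the complete $r$-graph $K_k^{(r)}$, put $t(k,r)\coloneqq1-\pi(K_k^{(r)})$. The best general lower bound on this quantity (see~\cite{LiuPikhurko}) is de Caen's inequality~\cite{deCaen83}
\begin{equation}\label{eq:deCaen}
t(k,r)\ge\binom{k-1}{r-1}^{-1}.
\end{equation}
Keevash~\cite{Keevash05} suggested that complete $r$-graphs attain $\Pi_r(m)$. Together with \eqref{eq:deCaen}, this would replace the constant in \eqref{eq:CHL} by about $1/\mathrm e$. We show that for large $r$ and $m$ it can be replaced by any constant.

\begin{theorem}\label{thm:main}
For every $C>0$ there is $r_0$ with the following property. If $r\ge r_0$ and $m$ is sufficiently large in terms of $r$ and $C$, then every $r$-graph $F$ with $m$ edges satisfies
\[
\pi(F)\le1-\frac{C}{m^{(r-1)/r}}.
\]
\end{theorem}

To compare this with \eqref{eq:deCaen}, define
\begin{equation}\label{eq:D}
s\coloneqq(r!\,m)^{1/r},\qquad
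D\coloneqq\frac{s^{r-1}}{(r-1)!}=\frac{rm}{s},\qquad
\kappa_r\coloneqq\liminf_{m\to\infty}D\cdot\bigl(1-\Pi_r(m)\bigr).
\end{equation}
Then $1/\mathrm e\le m^{(r-1)/r}/D\le1$, and $D\sim\binom{k-1}{r-1}$ when $m=\binom kr$ and $k\to\infty$. Thus \eqref{eq:CHL} gives $\kappa_r=\Omega(r^{-2})$, de Caen's bound corresponds to the value $1$, and Theorem~\ref{thm:main} says that $\kappa_r\to\infty$. In particular, for all large $r$ and all $k\ge k_0(r)$, de Caen's bound holds for every $r$-graph with $\binom kr$ edges.

Disjoint unions give $t(j\alpha+1,r)\le j^{1-r}t(\alpha+1,r)$; see~\cite{Sidorenko21}. Letting $j\to\infty$, we obtain $t(\alpha+1,r)\ge\kappa_r(r-1)!/\alpha^{r-1}$. Since $\binom\alpha{r-1}\ge\alpha^{r-1}/(2(r-1)!)$ for $\alpha\ge r^2$, this improves \eqref{eq:deCaen} itself.

\begin{corollary}\label{cor:cliques}
For all $k>r^2$ we have $t(k,r)\ge\frac{\kappa_r}2\binom{k-1}{r-1}^{-1}$, where $\kappa_r\to\infty$ as $r\to\infty$.
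\end{corollary}

Some lower bound on $k$, and on $m$ in Theorem~\ref{thm:main}, is necessary. Pikhurko~\cite{Pikhurko25} showed that \eqref{eq:deCaen} is tight up to a constant factor when $k-r$ is fixed, and Gao, Kuang, Pikhurko, and Wang~\cite{GKPW} proved that $t(r+1,r)\le4/(r+2)$.

We also give two explicit bounds. The first improves \eqref{eq:CHL} for every $r$ when $m$ is large, and the second improves it for every $m$ when $r\ge10$.

\begin{theorem}\label{thm:explicit}
Let $r\ge3$.
\begin{enumerate}
\item[\textup{(i)}] We have $\kappa_r\ge\Gamma\bigl(\frac r{r-1}\bigr)^{r-1}>0.56$. Hence $\Pi_r(m)\le1-\frac15m^{-(r-1)/r}$ for all sufficiently large $m$.
\item[\textup{(ii)}] For every $m\ge1$ we have $\Pi_r(m)\le1-\frac1{40r}m^{-(r-1)/r}$.
\end{enumerate}
\end{theorem}

For $r=3$ and large $m$, part~(i) raises the constant in \eqref{eq:CHL} from below $0.018$ to $0.475$.

Several questions remain open. We do not decide whether complete $r$-graphs attain $\Pi_r(m)$, whether $\kappa_r\ge1$ for every $r$, or whether an absolute constant works in \eqref{eq:CHL} for all $m$. Our proof gives only an extremely slow growth of $\kappa_r$. In the other direction, Corollary~\ref{cor:cliques} and Sidorenko's upper bound on $t(r^2+1,r)$ (see~\cite{Sidorenko97,LiuPikhurko}) give $\kappa_r=O(r^2\log r)$.

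We take from~\cite{CHL} the conditional failure probabilities, the potentials $\Phi$ and $\Xi$, and the final use of the Local Lemma. Theorem~\ref{thm:explicit}(ii) is their argument with a sharper count. Claim~\ref{clm:run}(iii) is a martingale version of a standard consequence of Harris's inequality~\cite{Harris}. The constant in Theorem~\ref{thm:explicit}(i) is the one in the Caro--Tuza bound for independent sets~\cite{CaroTuza}, and its proof uses the H\"older bound on the spectral radius; see~\cite{Nikiforov,BaiLu}. The main new ingredient is Claim~\ref{clm:cover}.

\section{Proof of the main theorem}\label{sec:proof}

We map the vertices of $F$ to the host at random and let some edges fail. Choosing one vertex from each failed edge would remove about $\mu/r$ of the vertices, where $\mu$ is the factor that we wish to gain. Claims~\ref{clm:cover} and~\ref{clm:balanced} show that, for large $r$, a well-spread $\eps/r$ fraction already meets all failed edges. These vertices interact so little that they can be mapped again one at a time. Claim~\ref{clm:run} supplies the concentration estimates, and Claim~\ref{clm:complete} disposes of the vertices of small degree. These two claims hold for every $r\ge3$ and are used again in Section~\ref{sec:explicit}.

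Fix $r\ge3$ and $\mu>0$. Let $F$ be an $r$-graph with $m$ edges and no isolated vertices, and put $q\coloneqq\mu/D$. Let $H$ be an $n$-vertex $r$-graph with $1-r!|H|/n^r\le q$. Forbidding all homomorphic images of $F$ does not change the Tur\'an density~\cite[Section~2]{Keevash11}. So, to prove $\pi(F)\le1-q$, it suffices to find a homomorphism $F\to H$. Asymptotic notation refers to $m\to\infty$ with all other constants fixed, and is uniform in $F$ and $H$. We write $\ell_v\coloneqq q\,d(v)$, so that $\sum_v\ell_v=\mu s$, and $z^S\coloneqq\prod_{i\in S}z_i$.

We call the vertices of $H$ \emph{values}. The \emph{measure} of a set of values is its size divided by $n$, and $\E_x$ is the average over a value $x$. An edge of $F$ \emph{fails} if its image is not an edge of $H$. For a tuple $a$ of $j\le r$ values, let $\gamma(a)$ be the probability that $a$, together with $r-j$ independent uniform values, does not form an edge of $H$. Then $\gamma(\emptyset)\le q$ and $\E_x\gamma(a,x)=\gamma(a)$ for $j<r$. We also allow a blank symbol $*$, and put $\gamma(a)=0$ if $a$ contains it.

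Given $a_1,\dots,a_k\in V(H)\cup\{*\}$, define
\[
\Xi_k\coloneqq\sum_{S\subseteq[k],\,|S|\le r-1}s^{r-1-|S|}\gamma(a_S),
\qquad
\Delta_k(x)\coloneqq\sum_{S\subseteq[k],\,|S|\le r-2}s^{r-2-|S|}\gamma(a_S,x).
\]
A value $x$ is \emph{tame} at time $k$ if $\Delta_k(x)\le s^{-3/4}$. Note that $\Delta_k(x)$ is nondecreasing in $k$. A \emph{run} with bounds $z_1,\dots,z_N$ is a random process with $N=O(s)$ steps, where the $z_k\ge1$ are fixed numbers of size $O(1)$. The outcome $a_k$ of step $k$ is either $*$ or a value that is tame at time $k-1$. Given the past, it equals any particular value with probability at most $z_k/n$.

\begin{claim}\label{clm:run}
In a run, with probability $1-o(1)$, we have $\Xi_N\le\log s$, the values that are not tame always have measure $o(1)$, and any $s^{O(1)}$ prescribed instances of the following statements hold with uniform errors. Here $j$ is a fixed time, and weights are nonnegative, of size $O(s^{r-1-|S|})$, and zero for $|S|\ge r$.
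\begin{enumerate}
\item[\textup{(i)}] For $k\ge j$ and $S\subseteq[k]$, let $w_k(S)$ be weights determined at time $\max\{j,k-1\}$. Suppose that $w_k(S)+z_kw_k(S\cup\{k\})\le w_{k-1}(S)$ for $k>j$ and $S\subseteq[k-1]$. Then $W_k\coloneqq\sum_Sw_k(S)\gamma(a_S)$ satisfies $W_k\le W_j+o(1)$ for all $k\ge j$.
\item[\textup{(ii)}] If weights $w(S)$, $S\subseteq[N]$, are determined at time $j$, then
\[
\sum_Sw(S)\gamma(a_S)\le\sum_Sw(S)z^{S\setminus[j]}\gamma(a_{S\cap[j]})+o(1).
\]
\item[\textup{(iii)}] If $\mathcal L$ is a fixed family of $(r-1)$-subsets of $[N]$, then the values $x$ with $\gamma(a_I,x)=0$ for all $I\in\mathcal L$ have measure at least $\exp\bigl(-q\sum_{I\in\mathcal L}z^I\bigr)-o(1)$.
\end{enumerate}
\end{claim}

\begin{proof}
We have $\Xi_0=O(1)$, $\Xi_k=\Xi_{k-1}+\Delta_{k-1}(a_k)$, and $\E_x\Delta_k(x)\le\Xi_k/s$. Hence $\E\,\Xi_N\le\Xi_0\prod_k(1+z_k/s)=O(1)$, and $\Xi_N\le\log s$ with probability $1-o(1)$. As long as $\Xi_k\le\log s$, the values that are not tame have measure at most $s^{-1/4}\log s$.

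For~(i), the hypothesis makes $W_k$ a supermartingale. The part of $W_k$ that depends on $a_k$ is nonnegative and is $O(\Delta_{k-1}(a_k))=O(s^{-3/4})$. By the Azuma--Hoeffding inequality~\cite{McDiarmid}, an increase by $s^{-1/5}$ has probability $\exp(-\Omega(s^{1/10}))$, which permits the union bound. Part~(ii) is the case $w_k(S)=\sum_{S'\cap[k]=S}w(S')z^{S'\setminus[k]}$.

For~(iii), put $\psi_k(x)\coloneqq\sum_{I\in\mathcal L}z^{I\setminus[k]}\gamma(a_{I\cap[k]},x)$. Let $h_k(x)=1$ if $x$ is not tame at time $k$. For tame $x$, let $h_k(x)=0$ if $\gamma(a_I,x)=1$ for some $I\in\mathcal L$ with $I\subseteq[k]$, and let $h_k(x)=\exp(-\psi_k(x))$ otherwise. Let $\alpha^-(x)$ and $\alpha^+(x)$ be the contributions of the sets $I\ni k$ to $\psi_{k-1}(x)$ and $\psi_k(x)$. If $x$ is tame at time $k-1$, then $\alpha^-(x)=O(s^{-3/4})$ and
\[
h_k(x)\ge h_{k-1}(x)\exp(\alpha^-(x))\bigl(1-\alpha^+(x)\bigr).
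\]
This also holds when $h_k(x)$ drops to $0$, because then $\alpha^+(x)\ge1$. For all other $x$ we have $h_k(x)=h_{k-1}(x)$.

Given the past, $\alpha^+(x)$ has mean at most $\alpha^-(x)$. Also $\E_x\alpha^+(x)=O(\Delta_{k-1}(a_k))=O(s^{-3/4})$. Since $\exp(t)(1-t)\ge1-t^2$ for $0\le t\le1$, the increment of $\E_xh_k(x)$ is bounded below by a random variable of size $O(s^{-3/4})$ whose conditional mean is at least $-O(s^{-3/2})$. As before, $\E_xh_N(x)\ge\E_xh_0(x)-o(1)$ except with probability $\exp(-\Omega(s^{1/10}))$. Jensen's inequality gives $\E_xh_0(x)\ge\exp(-q\sum_Iz^I)$. Discarding the values that are not tame proves~(iii).
\end{proof}

We next reduce the problem to $O(s)$ vertices of $F$. Given a constant $Z\ge2$, put
\[
V_1\coloneqq\left\{v\in V(F)\colon\ell_v\ge\frac{1}{8r(4Z)^r}\right\},\qquad\text{so that }|V_1|=O(s).
\]

\begin{claim}\label{clm:complete}
Consider a run with bounds at most $Z$ in which each step is attached to a fixed vertex of $V_1$, with at most two steps per vertex. Suppose that with probability $1-o(1)$ it yields a homomorphism $\varphi\colon F[V_1]\to H$ in which each $\varphi(v)$ is the outcome of a step attached to $v$. Then, for large $m$, there is a homomorphism $F\to H$.
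\end{claim}

\begin{proof}
We extend $\varphi$ using $t_0\coloneqq\lceil32r(2Z)^r\mu s\rceil$ further steps with bound $2$. Let $U$ be the current set of unassigned vertices, and put
\[
p_e\coloneqq\gamma(\varphi(e\setminus U)),\qquad\Phi\coloneqq\sum_{e\in F}|e\cap U|\,p_e.
\]
At each step, pick $v\in U$ with $\sum_{e\ni v}p_e\ge1/(4r)$. Call a value \emph{allowed} if it is tame and assigning it to $v$ completes no failed edge. If the allowed values have measure at least $1-1/(2r)$, assign one of them uniformly at random. If they do not, or if there is no such $v$, stop; all later outcomes are $*$.

An edge $e\ni v$ with $|e\cap U|=j$ changes $\Phi$ in expectation by at most
\begin{equation}\label{eq:drift}
\left(\frac{j-1}{1-1/(2r)}-j\right)p_e\le-\frac{p_e}2.
\end{equation}
So each assignment decreases $\Phi$ by at least $1/(8r)$ in expectation. Initially $\E\Phi\le r(2Z)^rqm=(2Z)^r\mu s$, where we count $\Phi$ as $0$ if the given run is unsuccessful. Hence, with probability at least $3/4$, there are fewer than $t_0$ assignments.

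We show that a lack of allowed values is unlikely. Suppose that $t$ steps remain and $v\in U$. For a set $S$ of at most $r-1$ assigned vertices, let $d_v(S)$ count the edges $e\ni v$ with $e\setminus U=S$. Define
\[
c_v\coloneqq\sum_S2^{r-1-|S|}\min\left\{d_v(S),\binom t{r-1-|S|}\right\}\gamma(\varphi(S)).
\]
Claim~\ref{clm:run}(ii), with $j=0$ and summed over all choices of steps attached to $S$, shows that initially $c_v\le(4Z)^r\ell_v+o(1)\le1/(8r)+o(1)$. When $u\ne v$ is assigned, $d_v(S)$ splits into the new numbers $d_v(S)$ and $d_v(S\cup\{u\})$. By Pascal's identity, the weights in $c_v$ satisfy the hypothesis of Claim~\ref{clm:run}(i), provided we set them to zero once $v$ is assigned or the process stops. Thus, with probability $1-o(1)$, we have $c_v\le1/(8r)+o(1)$ for all $v$ at all times. The terms with $|S|=r-1$ bound the measure of the values that complete a failed edge at $v$, so there are always enough allowed values.

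With positive probability, therefore, we reach a partial map with no failed edge and with $\sum_{e\ni v}p_e<1/(4r)$ for every $v\in U$. Map $U$ independently and uniformly. For each unfinished edge, the failure probabilities of the edges sharing an unassigned vertex with it, itself included, sum to less than $1/4$. The Local Lemma~\cite{ErdosLovasz}, with weights $2p_e$ as in~\cite[Claim~2.4]{CHL}, shows that with positive probability no edge fails.
\end{proof}

We now come to the covering statement. It concerns an arbitrary finite product space. Let $Y=(Y_x)_{x\in B}$ be independent variables, and let $\mathcal E$ be a finite multiset of subsets of $B$, called edges. Each $e\in\mathcal E$ has a failure event determined by $(Y_x)_{x\in e}$. For $U\subseteq B$, let $p_e(U)$ be the conditional probability of this event given $(Y_x)_{x\notin U}$. We write $\theta(e)\coloneqq\sum_{x\in e}\theta_x$.

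\begin{claim}\label{clm:cover}
For all $\lambda\ge1$ and $\delta,\eps_0\in(0,1)$ there is $r_0$ such that for each $r\ge r_0$ the following holds with some $\eta>0$. Suppose that $\delta r\le|e|\le r$ for all $e\in\mathcal E$, and that for all $x\in B$ and $U\subseteq B\setminus\{x\}$,
\begin{equation}\label{eq:hyp}
\sum_{e\ni x}p_e(B)\le\lambda,
\qquad
\E\max_{u\in U}\sum_{e\ni x,u}p_e(U)\le\eta.
\end{equation}
Then there is a function $\theta=\theta(Y)\in[0,1]^B$ such that $\theta(e)\ge1$ for every failed edge $e$, and $\E\theta_x\le\eps_0/r$ for every $x\in B$.
\end{claim}

\begin{proof}
The idea is to put weight on vertices that lie in $k$ failed edges. Such vertices may be rare, so we must show that a typical failed edge contains many of them. We first find a scale at which the edges through a vertex are nearly independent.

Put $\eps\coloneqq\delta\eps_0/(200\lambda)$, $k\coloneqq\lceil\lambda/\eps\rceil$, and $M\coloneqq\lceil8k(1+k)^3/\eps^2\rceil$. Choose $T_M\ge1/\eps$, and then $T_{M-1},\dots,T_0$, each sufficiently large in terms of the previous choices. Let $r\ge T_0$, and let $\eta$ be sufficiently small. Give each $x\in B$ an independent uniform label $\omega_x\in[0,r]$, and put $L_i\coloneqq\{x\colon\omega_x\le T_i\}$. Thus $L_0\supseteq\dots\supseteq L_M$.

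\emph{Step 1: most scales have little overlap.} Fix $x\in B$. For $e\ni x$, define
\[
p_e^i\coloneqq p_e(L_i\setminus\{x\}),\qquad
X_i\coloneqq\sum_{e\ni x}p_e^i,\qquad
Q_e^i\coloneqq\sum_{\substack{f\ni x\\ (f\cap e\cap L_{i-1})\setminus\{x\}\ne\emptyset}}p_f^i.
\]
These quantities do not depend on $\omega_x$, and $\E X_i\le\lambda$. We claim that
\begin{equation}\label{eq:scales}
\sum_{i=1}^MG_i\le\eps M,\qquad\text{where}\quad
G_i\coloneqq\E\sum_{e\ni x}p_e^i\,\one\Bigl[X_{i-1}\le k,\ X_i\le k,\ Q_e^i>\frac{\eps}{4k}\Bigr].
\end{equation}
Condition on all labels and on the variables outside $L_{i-1}\setminus\{x\}$, and write $\E'$ for the conditional expectation. Now $p_e^i$ and $X_i-Q_e^i$ depend on disjoint sets of variables, and $\E'p_e^i=p_e^{i-1}$. Moreover $\E'Q_e^i\le r\xi$, where $\xi\coloneqq\max_{u\in L_{i-1}\setminus\{x\}}\sum_{f\ni x,u}p_f^{i-1}$ has mean at most $\eta$. The function $\phi(t)\coloneqq1/(1+t)$ is $1$-Lipschitz on $[0,\infty)$, so
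\[
\E'\bigl[p_e^i\,\phi(X_i-Q_e^i)\bigr]\le p_e^{i-1}\bigl(\E'\phi(X_i)+r\xi\bigr).
\]
Sum over $e$ and multiply by $\phi(X_{i-1})$. Using $t\phi(t)\le1$ and $(a-b)\phi(a)\phi(b)=\phi(b)-\phi(a)$, we obtain
\[
\E\Bigl[\phi(X_{i-1})\sum_{e\ni x}p_e^i\bigl(\phi(X_i-Q_e^i)-\phi(X_i)\bigr)\Bigr]
\le\E\phi(X_i)-\E\phi(X_{i-1})+r\eta.
\]
The left side is at least $\eps G_i/(4k(1+k)^3)$. The right sides sum to at most $1+Mr\eta\le2$. This proves \eqref{eq:scales}.

\emph{Step 2: truncation.} Fix $i\in[M]$, and write $T\coloneqq T_i$, $T'\coloneqq T_{i-1}$, $L\coloneqq L_i$, and $W\coloneqq L_{i-1}\setminus L$. Let $\mathcal F$ be generated by the labels and the variables outside $L$. Call an edge $e$ \emph{regular} if $|e\cap L|\le2T$ and $|e\cap W|\ge\delta T'/4$. By Chebyshev's inequality, each edge is irregular with probability at most $2\eps$.

Put $K\coloneqq T4^T\lambda/\eps$. Call a nonempty set $S\subseteq L$ \emph{heavy} if the sum of $p_f(L\setminus S)$ over the regular edges $f\supseteq S$ exceeds $K$. A regular edge contains at most $4^T$ subsets of $L$. So, by Markov's inequality,
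\begin{equation}\label{eq:heavy}
\Prb[x\text{ lies in a heavy set}]\le\frac Tr\cdot\frac{4^T\lambda}K=\frac\eps r.
\end{equation}
An edge \emph{fails cleanly} if it is regular, fails, and contains no heavy set. Given $\mathcal F$, this event depends only on the variables in $e\cap L$; let $p'_e$ be its conditional probability. For $P\subseteq L$, grouping the edges $f$ by $f\cap P$ gives
\begin{equation}\label{eq:trunc}
\sum_{f\colon f\cap P\ne\emptyset}\Prb\bigl[f\text{ fails cleanly}\mid\mathcal F,(Y_u)_{u\in P}\bigr]\le2^{|P|}K.
\end{equation}

\emph{Step 3: stars.} Let $x\in W$ and $X'\coloneqq\sum_{e\ni x}p'_e\le X_i$. Here and below, $X'$, $X_i$, and $Q_e^i$ refer to the vertex $x$ under discussion. A \emph{$j$-star} at $x$ is a sequence of $j$ regular edges containing $x$ whose intersections with $L$ are pairwise disjoint. It \emph{occurs} if all its members fail cleanly; given $\mathcal F$, these events are independent. Let $\sigma_x$ be the number of occurring $k$-stars at $x$ divided by $k(X')^{k-1}$, with $\sigma_x=0$ if $X'=0$. Then $\E[\sigma_x\mid\mathcal F]\le X'/k$.

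For $e\ni x$, say that $x$ is \emph{good} for $e$ if
\[
X'\ge\eps,\qquad\max\{X_{i-1},X_i\}\le k,\qquad Q_e^i\le\frac\eps{4k},\qquad\max_{u\in L}\sum_{f\ni x,u}p_f^i\le\sqrt\eta.
\]
This is determined by $\mathcal F$. Let $\beta_x\coloneqq1$ if $\max\{X_{i-1},X_i\}>k$. Otherwise let $\beta_x$ count the cleanly failing edges $e\ni x$ for which $x$ is not good. Treating the four conditions in turn, we get
\begin{equation}\label{eq:cost}
\E[\sigma_x+\beta_x\mid x\in W]\le\frac\lambda k+\Bigl(\eps+\frac{2\lambda}k+G_i+k\sqrt\eta\Bigr)\le5\eps+G_i.
\end{equation}

Now condition on $\mathcal F$, and fix a regular edge $e$ with $g\ge\delta T'/8$ good vertices. For each good $x$, consider the $(k-1)$-stars at $x$ whose members meet $e\cap L_{i-1}$ only in $x$. Let $\tau_x$ be the number of these that occur, divided by $(X')^{k-1}$. The variables $\tau_x$ are jointly independent of the failure of $e$. If $e$ fails cleanly, then $\sigma_x\ge\tau_x$, because $e$ can be inserted into such a star in $k$ positions.

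Choose the members of such a star one at a time. At each choice, the admissible edges have total weight $p'$ at least $X'-Q_e^i-2kT\sqrt\eta\ge(1-1/(2k))X'$. Hence $\E[\tau_x\mid\mathcal F]\ge1/2$.

Two stars contribute to the variance of $\sum_x\tau_x$ only if they share a vertex of $L$. We bound the sum of the probabilities that both occur. The first star contributes at most $gk^{k-1}$. Expose its variables in $L$. By \eqref{eq:trunc}, a member of the second star that meets these variables, together with its position, contributes a factor at most $k2^{2kT}K$. This member determines the centre of the second star, since it meets $e\cap L_{i-1}$ in just one vertex. Expose the other members one at a time. By \eqref{eq:trunc} and $X_i\le k$, each contributes a factor at most $k+2^{4kT}K$. Since $X'\ge\eps$, the variance is at most $C_1g$, where $C_1$ depends only on $\lambda,\eps$, and $T$. As $T'$ is large,
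\[
\Prb\Bigl[\sum_x\tau_x<\frac g4\Bigm|\mathcal F\Bigr]\le\frac{16C_1}g\le\eps.
\]
Call an edge \emph{unlucky} if it is irregular, or if it is as above and $\sum_x\tau_x<g/4$. Then $e$ fails and is unlucky with probability at most $3\eps p_e(B)$.

\emph{Step 4: the cover.} Define
\[
\theta_x^{(i)}\coloneqq\frac{32(\sigma_x+\beta_x)}{\delta T'}\one[x\in W]+\one[x\text{ lies in a heavy set}]+\frac{|\{e\ni x\colon e\text{ fails and is unlucky}\}|}{\delta r}.
\]
Let $e$ be a failed edge. If it is unlucky or contains a heavy set, the last two terms give $\theta^{(i)}(e)\ge1$. Otherwise it fails cleanly. Then either at least $\delta T'/8$ vertices of $e\cap W$ are not good, and each has $\beta_x\ge1$, or $\sum_{x\in e\cap W}\sigma_x\ge\delta T'/32$. In both cases $\theta^{(i)}(e)\ge1$.

Average $\theta^{(i)}$ over $i$ and over the labels, and truncate each coordinate at $1$. The result $\theta$ still satisfies $\theta(e)\ge1$ for every failed edge. By \eqref{eq:scales}, \eqref{eq:heavy}, and \eqref{eq:cost},
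\[
\E\theta_x\le\frac1r\left(\frac{192\eps}\delta+\eps+\frac{3\lambda\eps}\delta\right)\le\frac{\eps_0}r.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $\mu\ge1$; it suffices to treat $\mu=\max\{1,\mathrm eC\}$. Put $Z\coloneqq3\exp(8\mu)$. Choose $\eps,\delta\in(0,1)$ and $K\ge1$, in this order, such that
\begin{equation}\label{eq:constants}
8\mu\bigl(\exp(7\eps Z)-1\bigr)\le\frac1Z,\qquad
\Bigl(\frac{\eps t}{4\mu}\Bigr)^t\ge\frac12\ \text{ for }0<t\le\delta,\qquad
\frac{9\mu\exp(-K)}\delta\le\eps.
\end{equation}
Let $r$ be sufficiently large in terms of these constants. We construct a run as in Claim~\ref{clm:complete}, and from now on consider only the edges of $F[V_1]$. Put $A\coloneqq\{v\colon\ell_v>4\mu\}$ and $B\coloneqq V_1\setminus A$. Then $|A|\le s/4$.

For each edge $e\not\subseteq A$ we define a probability distribution $b_e$ on $e\cap B$. Call $e$ \emph{large} if $|e\cap B|\ge\delta r$, and in that case let $b_e$ be uniform. Otherwise call $e$ \emph{small}, and put $b_e(x)\coloneqq1/(h_e\ell_x)$, where $h_e\coloneqq\sum_{u\in e\cap B}1/\ell_u$. For every $x\in B$,
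\begin{equation}\label{eq:small}
q\sum_{\text{small }e\ni x}b_e(x)\le\frac{2\eps}r.
\end{equation}
Indeed, the edges with $h_e\ge r/\eps$ contribute at most $\eps/r$. If $e$ is small, $h_e<r/\eps$, and $j=|e\cap B|$, then the AM--GM inequality and \eqref{eq:constants} give $\prod_{u\in e}\ell_u\ge(4\mu)^{r-j}(\eps j/r)^j\ge(2\mu)^r$. Hence $\prod_{u\in e\setminus\{x\}}\ell_u\ge2^{r-2}\mu^{r-1}$. The sum of such products over all $(r-1)$-sets is at most $(\mu s)^{r-1}/(r-1)!=\mu^{r-1}D$. So these edges contribute at most $2^{2-r}\mu\le\eps/r$.

The first stage assigns the vertices of $A$ in turn, with bound $1+1/(2r)$; note that $(1+1/(2r))^r<2$. Each vertex receives a uniform tame value that completes no failed edge, provided such values have measure at least $1-1/(3r)$. Otherwise the outcome is $*$. By Claim~\ref{clm:run}(ii), the excluded measure is at most $2q\binom{|A|}{r-1}+o(1)\le2\mu4^{1-r}+o(1)$. So, with probability $1-o(1)$, no outcome is $*$ and $\Xi_{|A|}\le\log s$. By the same claim and \eqref{eq:small}, we may also assume that the numbers $p_e\coloneqq\gamma(a_{e\cap A})$ satisfy, for all $x\in B$,
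\begin{equation}\label{eq:afterA}
\sum_{e\ni x}p_e\le9\mu,\qquad\sum_{\text{small }e\ni x}b_e(x)p_e\le\frac{5\eps}r.
\end{equation}

The second stage gives each $x\in B$ an independent uniform value $Y_x$. The outcome of the corresponding step, which has bound $1$, is $Y_x$ if this value is tame and $*$ otherwise. With probability $1-o(1)$, the set $R_0$ of vertices with outcome $*$ has size $o(s)$. For an $(r-1)$-set $I\subseteq V_1$, let $B_I\coloneqq\{x\in B\colon I\cup\{x\}\in F\}$. Put $p\coloneqq7\eps/r$.

\begin{claim}\label{clm:balanced}
With probability $1-o(1)$, there is a set $R$ with $R_0\subseteq R\subseteq B$ that meets every edge failing under the values chosen so far, and satisfies $|R\cap B_I|\le p|B_I|+o(s)$ for all $I$.
\end{claim}

\begin{proof}
Condition on a successful first stage. We apply Claim~\ref{clm:cover} to the sets $e\cap B$ with $e$ large, taking $\lambda=9\mu$ and $\eps_0=\eps/K$. The first condition in \eqref{eq:hyp} follows from \eqref{eq:afterA}. For the second, group the edges containing $x$ and $u\in U$ by $S=e\setminus U$. Each group has at most $|V_1|^{r-1-|S|}$ edges. So the maximum in \eqref{eq:hyp} is at most the sum of $|V_1|^{r-1-|S|}\gamma(\text{values on }S)$ over all $S\ni x$ with $|S|\le r-1$. This sum has mean $O(\Xi_{|A|}/s)=o(1)$. Let $\theta^*(Y)$ be the resulting cover, and set $\theta^*_x=0$ on $A$.

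For $\theta\in[0,\log m]^B$, define the convex functions
\[
u_x(\theta)\coloneqq\theta_x+\sum_{\text{failed }e\ni x}b_e(x)\exp(-\theta(e\cap B)).
\]
By \eqref{eq:constants} and \eqref{eq:afterA}, we have $\E u_x(K\theta^*)\le p$. For $w\in[0,1]^B$, put $f_w(Y)\coloneqq\min_\theta\sum_xw_x(u_x(\theta)-p)$, so that $\E f_w\le0$. Changing one value $Y_v$ changes $f_w$ by at most $1+\log m$, because we may raise $\theta_v$ to $\log m$. McDiarmid's inequality~\cite{McDiarmid} gives $\Prb[f_w>s^{2/3}]\le\exp(-\Omega(s^{1/3}/\log^2s))$. Hence, with probability $1-o(1)$, we have $f_w\le s^{2/3}$ whenever $w$ is an average of $\lceil s^{1/4}\rceil$ indicator vectors of sets $B_I$.

By random sampling, every convex combination of these indicators is within $\ell^1$-distance $O(s^{7/8})$ of such an average. A minimizer in the definition of $f_w$ can be taken to satisfy $u_x\le1+\log m$ for all $x$, by raising each offending $\theta_x$ to $\log m$. Thus $f_w\le o(s)$ for all convex combinations $w$. The minimax theorem gives a single $\theta$ with
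\[
\sum_{x\in B_I}u_x(\theta)\le p|B_I|+o(s)\qquad\text{for all }I.
\]

It remains to round $\theta$. Let $R_1$ be the set of vertices of $B$ in more than $s^{1/4}$ failed edges. By \eqref{eq:afterA} and Markov's inequality, $|R_1|=o(s)$ with probability $1-o(1)$. Select each $x\in B$ independently with probability $1-\exp(-\theta_x)$. Then, for each failed edge $e$ that avoids $R_1$ and the selected vertices, select one more vertex according to $b_e$. The expected number of selections in $B_I$ is at most $\sum_{x\in B_I}u_x(\theta)$. This number changes by at most $1+s^{1/4}$ with the choice at a vertex, and by at most $1$ with the choice at each of the $O(s^{5/4})$ relevant edges. By McDiarmid's inequality, some outcome is within $s^{4/5}$ of the mean for every $I$. Let $R$ consist of $R_0$, $R_1$, and the selected vertices.
\end{proof}

The third stage has one step with bound $Z$ for each vertex of $B$. Erase the values on $R$, and let the steps outside $R$ have outcome $*$. Each $v\in R$ in turn receives a uniform tame value that completes no failed edge, provided such values have measure at least $1/Z$. Otherwise, or if there is no set $R$, the outcome is $*$. It remains to show that, with probability $1-o(1)$, there are enough values for every $v\in R$.

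Apply Claim~\ref{clm:run}(iii) to the link of each $v\in B$ and the outcomes of the first two stages. Values of measure at least $\exp(-2\ell_v)-o(1)\ge3/Z-o(1)$ make no edge $e$ with $e\cap R=\{v\}$ fail.

For the other edges, let $J\subseteq B\setminus\{v\}$ with $1\le|J|\le r-1$. Define
\[
g_v(J)\coloneqq\sum_{e\supseteq J\cup\{v\}}\gamma\bigl(a_{e\setminus(J\cup\{v\})}\bigr),
\]
again using the outcomes of the first two stages. Claim~\ref{clm:run}(ii), with weights $s^{|J|}$, gives $g_v(J)\le2q\,d(J\cup\{v\})+o(s^{-|J|})$ for all $v$ and $J$ simultaneously. Apply the same claim from the start of the third stage. The values excluded at $v$ by edges with another vertex in $R$ have measure at most
\begin{equation}\label{eq:refill}
\sum_{\emptyset\ne J\subseteq R\setminus\{v\}}Z^{|J|}g_v(J)+o(1)
\le2q\sum_{\emptyset\ne J\subseteq R\setminus\{v\}}Z^{|J|}d(J\cup\{v\})+o(1).
\end{equation}
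Let $n_j$ count the ordered $(r-1)$-tuples that form an edge with $v$ and have their first $j$ entries in $R$. Fixing all entries except the $j$th and using Claim~\ref{clm:balanced}, we get $n_j\le pn_{j-1}+o(s^{r-1})$. Therefore the sum of $d(J\cup\{v\})$ over the $j$-sets $J\subseteq R\setminus\{v\}$ is at most $\binom{r-1}jp^jd(v)+o(s^{r-1})$. By \eqref{eq:constants}, the right side of \eqref{eq:refill} is at most
\[
2\ell_v\bigl((1+pZ)^{r-1}-1\bigr)+o(1)\le\frac1Z+o(1).
\]
So values of measure at least $2/Z-o(1)$ remain for every $v\in R$. The resulting map is a homomorphism $F[V_1]\to H$, and Claim~\ref{clm:complete} gives $\pi(F)\le1-\mu/D$.
\end{proof}

\section{Proof of the explicit bounds}\label{sec:explicit}

For the first bound, we assign the vertices of $V_1$ in a single pass. Their order is random, but biased by an approximate Perron vector so that vertices in dense parts of $F$ come early.

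\begin{proof}[Proof of Theorem~\ref{thm:explicit}(i)]
Fix $0<\mu<\Gamma(\frac r{r-1})^{r-1}$, and choose $\eps>0$ so that $\nu\coloneqq(1+\eps)^r\mu$ satisfies the same inequality. The function $f(y)\coloneqq\exp(-\nu y^{r-1})$ has integral $\Gamma(\frac r{r-1})\nu^{-1/(r-1)}>1$ over $[0,\infty)$. So it is a probability density on some interval $[0,y_0]$. Put $Z\coloneqq\max\{2,(1+\eps)/f(y_0)\}$. We may assume that $V_1\ne\emptyset$, and we consider only the edges of $F[V_1]$.

If $\rho_v>0$ and $\sum_{v\in V_1}\rho_v^r=1$, then H\"older's inequality gives $r\sum_e\rho^e\le rm^{1-1/r}(r!)^{-1/r}=D$. Choose such a $\rho$ maximizing $r\sum_e\rho^e+|V_1|^{-1}\sum_v\log\rho_v$. The Lagrange conditions say that $r\sum_{e\ni v}\rho^e+|V_1|^{-1}=\Lambda\rho_v^r$ for some $\Lambda$. Summing over $v$ gives $\Lambda\le rD+1$. Hence
\begin{equation}\label{eq:perron}
\sum_{e\ni v}\rho^{e\setminus\{v\}}\le(D+1)\rho_v^{r-1}\qquad\text{for all }v\in V_1.
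\end{equation}

Choose independent numbers $y_v$ with density $f$ on $[0,y_0]$. Order $V_1$ by increasing $y_v/\rho_v$, and put $z_v\coloneqq(1+\eps)/f(y_v)$. Let $\beta_v$ be the sum of $qz^{e\setminus\{v\}}$ over the edges $e$ whose last vertex is $v$. For $u\ne v$,
\[
\E\bigl[z_u\one[u\text{ precedes }v]\bigm|y_v\bigr]\le(1+\eps)\frac{\rho_uy_v}{\rho_v}.
\]
By independence and \eqref{eq:perron}, $\E[\beta_v\mid y_v]\le q(D+1)(1+\eps)^{r-1}y_v^{r-1}\le\nu y_v^{r-1}$ for large $m$. Changing one $y_u$ changes $\beta_v$ by $O(qs^{r-2})=O(1/s)$. By McDiarmid's inequality, we can fix the numbers $y_v$ so that $\beta_v\le\nu y_v^{r-1}+o(1)$ for every $v$.

Process $V_1$ in this order. Give $v$ a uniform tame value that completes no failed edge if such values have measure at least $1/z_v$, and give it $*$ otherwise. This is a run with bounds $z_v$. By Claim~\ref{clm:run}(iii), with probability $1-o(1)$ the available measure at every $v$ is at least
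\[
\exp(-\beta_v)-o(1)\ge f(y_v)-o(1)\ge\frac1{z_v}.
\]
Claim~\ref{clm:complete} now gives $\kappa_r\ge\mu$. Finally, the convexity of $\log\Gamma$ gives $\Gamma(1+x)^{1/x}\ge\exp(\Gamma'(1))>0.56$ for $x>0$, and $0.56/\mathrm e>1/5$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:explicit}(ii)]
Now put $q\coloneqq m^{-(r-1)/r}/(40r)$. Start from the empty map and follow the process in the proof of Claim~\ref{clm:complete}, with no limit on the number of steps. This time call a value allowed if it forms an edge of $H$ with the outcomes of every $r-1$ earlier steps. Then no completed edge fails. Initially $\Phi\le rqm$, so by \eqref{eq:drift} the expected number of assignments is at most $8r^2qm$. It exceeds $N\coloneqq\lfloor10r^2qm\rfloor=\lfloor rm^{1/r}/4\rfloor$ with probability at most $4/5$.

After at most $N$ assignments, the values that are not allowed have measure at most $\sum_I\gamma(a_I)$, where $I$ ranges over the $(r-1)$-subsets of $[N]$. This sum has mean at most $(1-1/(2r))^{1-r}q\binom N{r-1}\le2q\binom N{r-1}$. So it exceeds $1/(2r)$ with probability at most
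\[
4rq\binom N{r-1}\le\frac1{10}\left(\frac{\mathrm er}{4(r-1)}\right)^{r-1}\le\frac{\mathrm e}{10}\left(\frac{\mathrm e}4\right)^2<\frac15.
\]
With positive probability, the process therefore stops with $\sum_{e\ni v}p_e<1/(4r)$ at every unassigned vertex. The Local Lemma completes the homomorphism as before.
\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{BaiLu}
S.~Bai and L.~Lu.
A bound on the spectral radius of hypergraphs with $e$ edges.
arXiv:1705.01593, 2017.

\bibitem{CaroTuza}
Y.~Caro and Zs.~Tuza.
Improved lower bounds on $k$-independence.
\emph{J. Graph Theory}, 15:99--107, 1991.

\bibitem{CHL}
S.~Chen, X.~Hou, and X.~Liu.
Improved Sidorenko bound for hypergraph Tur\'an densities.
arXiv:2610.18944, 2026.

\bibitem{deCaen83}
D.~de Caen.
Extension of a theorem of Moon and Moser on complete subgraphs.
\emph{Ars Combin.}, 16:5--10, 1983.

\bibitem{ErdosLovasz}
P.~Erd\H{o}s and L.~Lov\'asz.
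Problems and results on $3$-chromatic hypergraphs and some related questions.
In \emph{Infinite and Finite Sets}, pages 609--627. North-Holland, 1975.

\bibitem{GKPW}
J.~Gao, P.~Kuang, O.~Pikhurko, and Y.~Wang.
An improved bound on the minimum size of Tur\'an $(r+1,r)$-systems.
arXiv:2608.23967, 2026.

\bibitem{Harris}
T.~E. Harris.
A lower bound for the critical probability in a certain percolation process.
\emph{Proc. Cambridge Philos. Soc.}, 56:13--20, 1960.

\bibitem{Keevash05}
P.~Keevash.
The Tur\'an problem for hypergraphs of fixed size.
\emph{Electron. J. Combin.}, 12:N11, 2005.

\bibitem{Keevash11}
P.~Keevash.
Hypergraph Tur\'an problems.
In \emph{Surveys in Combinatorics 2011}, pages 83--140. Cambridge Univ. Press, 2011.

\bibitem{LiuPikhurko}
X.~Liu and O.~Pikhurko.
A note on the minimum size of Tur\'an systems.
\emph{Electron. J. Combin.}, 33(1):P1.4, 2026.

\bibitem{McDiarmid}
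C.~McDiarmid.
On the method of bounded differences.
In \emph{Surveys in Combinatorics 1989}, pages 148--188. Cambridge Univ. Press, 1989.

\bibitem{Nikiforov}
V.~Nikiforov.
Analytic methods for uniform hypergraphs.
arXiv:1308.1654, 2013.

\bibitem{Pikhurko25}
O.~Pikhurko.
Constructions of Tur\'an systems that are tight up to a multiplicative constant.
arXiv:2406.07443, 2024.

\bibitem{Sidorenko89}
A.~Sidorenko.
Extremal combinatorial problems in spaces with continuous measure.
\emph{Issled. Operatsi\u{\i} i ASU}, 34:34--40, 1989.

\bibitem{Sidorenko97}
A.~Sidorenko.
Upper bounds for Tur\'an numbers.
\emph{J. Combin. Theory Ser. A}, 77:134--147, 1997.

\bibitem{Sidorenko21}
A.~Sidorenko.
On Tur\'an numbers of the complete $4$-graphs.
arXiv:2009.12955, 2020.

\end{thebibliography}

\end{document}
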